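\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\ub}{\bar u}
\newcommand{\ob}{\bar\omega}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Finite speed of propagation of turbulence]{Finite speed of propagation of turbulence in incompressible flows and absence of interior anomalous dissipation in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider weak solutions of the incompressible Euler equations in $n\geq 2$ dimensions which satisfy the local energy inequality and belong to $L^1_tL^\infty_x$. We prove that if the initial velocity is of class $H^k$ in a ball, $k>\frac n2+1$, then the solution remains of class $H^k$ in a ball that shrinks at finite speed, however irregular it is elsewhere. In particular, vorticity cannot invade an irrotational region faster than a dimensional constant times the maximal speed of the fluid. This is a local form of the weak-strong principle, valid in spite of the nonlocal pressure.

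The underlying estimate is uniform in the viscosity. We deduce that suitable weak solutions of the 3D Navier-Stokes equations with no-slip boundary condition have no anomalous dissipation in the interior for a short time, if they are uniformly bounded in $L^{1+}_tL^\infty_{x,\loc}$ and their data are regular in the interior. The proof takes from \cite{BLN26} the use of a region that retreats faster than the fluid, and applies it to a pressure-free balance for the energy of the small scales.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\geq2$ and $\nu\geq0$. In an open subset of $\R^n$ we consider
\begin{equation}\label{eq:NSE}
\partial_tu-\nu\Delta u+\dv(u\otimes u)+\nabla p=0,\qquad \dv u=0,\qquad u(\cdot,0)=u_0 .
\end{equation}
These are the Navier-Stokes equations if $\nu>0$ and the Euler equations if $\nu=0$.

Turbulent jets, wakes and boundary layers are separated from the surrounding irrotational fluid by a sharp interface, which advances at a finite rate \cite{CK55}. For smooth Euler flows the persistence of irrotational regions is the classical theorem of Lagrange and Helmholtz. Turbulent flows, however, are modelled by weak solutions, and for these the theorem is false: a fluid at rest may start to move by itself \cite{Sc93,DS09}. The standard way to exclude this is to require, following \cite{DR00}, that energy is nowhere created:
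\begin{equation}\label{eq:LEI}
D:=-\Big[(\partial_t-\nu\Delta)\frac{|u|^2}{2}+\dv\Big(\Big(\frac{|u|^2}{2}+p\Big)u\Big)+\nu|\nabla u|^2\Big]\geq0 .
\end{equation}
We call such solutions \textit{locally dissipative}. They are still far from unique \cite{DS10,Is22,DK22}. Their main known rigidity property is weak-strong uniqueness \cite{Li96,BDS11}: in the absence of boundaries, a solution whose data are smooth \textit{everywhere} is smooth for a short time.

This principle says nothing once the data are singular somewhere, as for a vortex sheet, or once a wall is present. The convex integration solutions for vortex sheets in \cite{Sz11,MS23,GK22} are irregular in a zone that widens linearly in time, but this is a feature of the constructions. Since the pressure acts instantly at a distance, it is natural to ask:
\begin{itemize}
\item[]\textit{Can turbulence in one place make a distant laminar region turbulent at once?}
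\end{itemize}
For compressible flow the local theory rests on the finite speed of sound \cite{Da79,Wi18}. To the best of our knowledge the incompressible case has been open, even for bounded solutions in the plane that are initially at rest in the region considered. We address two precise versions of the question.
\begin{enumerate}[label={\bf Q\arabic*.},ref={\bf Q\arabic*}]
\item If a locally dissipative Euler solution is initially regular, or irrotational, in a ball, does it remain so in a smaller ball for a positive time?\label{Q1}
\item For 3D Navier-Stokes flows with no-slip walls, which may have singularities, is there an interior region in which the dissipation vanishes with the viscosity?\label{Q2}
\end{enumerate}

\subsection{Main results}
\subsubsection{Conditions on the solutions and the data}
Fix an integer $k>\frac n2+1$. For $n=2,3$ one may take $k=3$. We write $\omega=\curl u$ and use the scaled Sobolev norm
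\begin{equation}\label{eq:norm}
\|f\|_{x,r}:=\sum_{j=0}^{k-1}r^{j-\frac n2}\|\nabla^jf\|_{L^2(B(x,r))}.
\end{equation}
For a single solution on $B(R)\times[0,T]$ we assume that the \textit{total speed} is finite,
\begin{equation}\label{eq:A}\tag{\textbf{Condition A}}
a(t):=\|u(\cdot,t)\|_{L^\infty(B(R))}\in L^1(0,T),
\end{equation}
and that
\begin{equation}\label{eq:B}\tag{\textbf{Condition B}}
\omega_0:=\curl u_0\in H^{k-1}(B(R)).
\end{equation}
For a family $(u^\nu)_{0<\nu\leq1}$ in a bounded domain $\Omega\subset\R^3$, let $\Omega(r)$ be the set of points of $\Omega$ at distance at least $r$ from $\partial\Omega$. We assume that there is $\varepsilon>0$ such that, for all $r>0$,
\begin{equation}\label{eq:C}\tag{\textbf{Condition C}}
\sup_\nu\|u^\nu\|_{L^{1+\varepsilon}(0,T;L^\infty(\Omega(r)))}\leq N(r)<\infty,
\end{equation}
\begin{equation}\label{eq:D}\tag{\textbf{Condition D}}
\sup_\nu\|u_0^\nu\|_{L^2(\Omega)}<\infty,\qquad \sup_\nu\|\omega_0^\nu\|_{H^2(\Omega(r))}<\infty .
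\end{equation}

\subsubsection{Statement of results}
The first theorem answers \ref{Q1}. It assumes nothing outside the ball, and it uses no bound on the pressure. The solution concepts are made precise in Section \ref{ss:solutions}.

\begin{theorem}\label{thm:main}
There is $\kappa=\kappa(n,k)$ with the following property. Let $u$ be a locally dissipative solution of the Euler equations on $B(R)\times[0,T]$ satisfying \ref{eq:A} and \ref{eq:B}. Put
\begin{equation}\label{eq:Rt}
b:=\kappa R\|\omega_0\|_{0,R},\qquad R(t):=R-\kappa\int_0^t(a(s)+b)\,ds .
\end{equation}
Then, for every $t\in[0,T]$ with $R(t)>0$, we have $u(\cdot,t)\in H^k_{\loc}(B(R(t)))$ and
\begin{equation}\label{eq:mainest}
\|\omega(\cdot,t)\|_{x,d/20}\leq\frac{20\,b}{d}\qquad\text{whenever } d:=R(t)-|x|>0 .
\end{equation}
Moreover, $D=0$ in $\{|x|<R(t),\ 0<t<T\}$. In particular, if $\omega_0=0$ in $B(R)$, then
\begin{equation}\label{eq:irrot}
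\omega(\cdot,t)=0\quad\text{in }\Big\{|x|<R-\kappa\int_0^ta(s)\,ds\Big\}.
\end{equation}
\end{theorem}

For example, suppose that $|u|\leq U$ on $\R^n\times[0,T]$ and that $u_0$ is irrotational outside a closed set $\Sigma$, such as a vortex sheet. Then vorticity and dissipation are confined to $\{\dist(x,\Sigma)\leq\kappa Ut\}$. Thus no bounded locally dissipative solution has a turbulent zone that widens faster than linearly.

For H\"older continuous solutions the interface follows the fluid more closely. This gives a substitute for the theorem of Lagrange and Helmholtz.

\begin{theorem}\label{thm:lagrange}
Let $0<\gamma<1$, and let $u$ be a continuous locally dissipative solution of the Euler equations on $\R^n\times[0,T]$ with
$$\Lambda(t):=\int_0^t[u(\cdot,s)]_{C^\gamma(\R^n)}\,ds<\infty\qquad\text{for } t\leq T.$$
Let $X$ be any $C^1$ solution of $\dot X=u(X,t)$ on $[0,T]$. If $\omega_0=0$ in $B(X(0),R)$, then
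$$\omega(\cdot,t)=0\quad\text{in }\{|x-X(t)|<R-\kappa R^\gamma\Lambda(t)\}.$$
Hence a particle can lie in $\supp\omega(\cdot,t)$ only if it started within distance $(\kappa\Lambda(t))^{1/(1-\gamma)}$ of $\supp\omega_0$.
\end{theorem}

For $u\in L^\infty_tC^{1/3}_x$ this distance is $O(t^{3/2})$, which is the scaling of Richardson's law. Our last result concerns \ref{Q2}.

\begin{theorem}\label{thm:NSE}
Let $\Omega\subset\R^3$ be a smooth bounded domain. For $0<\nu\leq1$, let $u^\nu$ be suitable Leray-Hopf solutions on $\Omega\times[0,T]$, with no-slip boundary condition, satisfying \ref{eq:C} and \ref{eq:D}. Then for every compact $K\subset\Omega$ there are $t_K\in(0,T]$ and $\nu_K,C_K>0$ such that
\begin{equation}\label{eq:nodiss}
\nu\int_0^{t_K}\!\!\int_K|\nabla u^\nu|^2\,dx\,dt\leq C_K\,\nu\qquad\text{for }0<\nu\leq\nu_K .
\end{equation}
Furthermore, every sequence $\nu\to0$ has a subsequence along which
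$$u^\nu\to u^E\quad\text{in }L^\infty(0,t_K;L^2(K))\cap L^3(K\times(0,t_K))$$
for all such $K$. The limit solves the Euler equations on $\mathcal O\times(0,t_K)$ and belongs to $L^\infty(0,t_K;H^3(\mathcal O))$, for some open set $\mathcal O\supset K$.
\end{theorem}

\subsection{Related works and strategy}

\subsubsection{Localization under a bound on the total speed}
Our starting point is the work of Barker, Lopes Filho and Nussenzveig Lopes \cite{BLN26}. They introduced \ref{eq:C} in the inviscid limit problem and excluded interior anomalous dissipation for 2D Navier-Stokes flows with locally $L^p$ initial vorticity. Their key idea, which builds on \cite{AD23,CW23}, is to estimate the vorticity in a region whose boundary retreats faster than the fluid moves, so that nothing is carried into it. They also use the local Leray projection of \cite{CLM18,Kw23} to write an energy balance that needs no pressure bounds; see \cite{Wo15} for a related device.

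The vorticity estimate of \cite{BLN26} uses that the solutions are smooth and that there is no vortex stretching. The localized blow-up criterion of Chae and Wolf \cite{CW23} allows stretching, but concerns classical solutions. Tao's enstrophy localization \cite{Ta13} also uses a region shrinking with the total speed. Like the local smoothing results of \cite{JS14,BP20}, it relies on the viscosity and is not uniform as $\nu\to0$. Interior criteria for the emergence of weak Euler solutions, as in \cite{CV18,DN19}, assume some uniform regularity at positive times. In Theorem \ref{thm:NSE} this regularity is a conclusion.

\subsubsection{Relative energy}
The relative energy method goes back to Dafermos \cite{Da79}. Wiedemann \cite{Wi18} localized it for the compressible and incompressible Euler equations, and deduced finite speed of propagation in the compressible case. At a no-slip wall, Vasseur and Yang \cite{VY23} bounded the energy by which an inviscid limit can depart from a shear flow. Their bound is unconditional, but it does not say where the departure takes place.

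Comparison with a strong solution chosen in advance cannot prove Theorem \ref{thm:main}. Two incompressible flows that agree initially in a ball will in general differ there at once, because the exterior induces a potential flow in the ball.

\subsubsection{Strategy}
We compare $u$ with its own mollification $\ub$ at a scale $\ell$, as in \cite{CET94}. The mollifier is radial, so it reproduces harmonic functions. As a result $w=u-\ub$ is a local Leray projection of $u$, obtained by truncating the Biot-Savart kernel instead of the vorticity. For the same reason, the pressure in the energy balance of $w$ is determined by the velocity within distance $2\ell$.

We measure the solution by
$$\|\curl\ub\|_{H^{k-1}}+\ell^{-k}\|w\|_{L^2}$$
on balls. This is a Sobolev norm truncated at frequency $1/\ell$, in the spirit of \cite{CKSTT02}. It is finite for every weak solution, and it vanishes on potential flows. After a cancellation between the pressure and the transport terms, it obeys a closed estimate with constants independent of $\ell$ and with no source term. The estimate loses a larger ball at each step. We absorb this loss by letting the region retreat, with weights like those in the abstract Cauchy-Kovalevskaya theorem of Nirenberg and Nishida \cite{Ni72,Ni77}. An exponential layer at the edge of the region connects these weights to the bare energy bound. Finally we let $\ell\to0$, or take $\ell$ proportional to $\nu$.

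\subsection{Further remarks}

\begin{remark}[The energy inequality must be local]
By \cite[Theorem 4.1]{DS09}, for every bounded open set $Q\subset\R^n\times\R$ there is a bounded weak Euler solution with $|u|=1$ a.e.\ in $Q$ and $u=0$, $p=0$ outside $Q$. Add two such solutions, for $Q=B(1)\times(-1,1)$ and $Q=B(x_0,\frac12)\times(1,2)$, and start at a typical time in $(0,1)$. The total energy is non-increasing and $|u|\leq1$. Yet vorticity appears near $x_0$ before time $2$, however large $|x_0|$ is.
\end{remark}

\begin{remark}[The role of the total speed]
Hill's spherical vortex is a travelling wave $H(x-ct)$ in $\R^3$ with compactly supported vorticity and $D=0$. The solutions $\lambda^{3/2}H(\lambda(x-\lambda^{3/2}ct))$ all have the same energy, and their cores enter irrotational fluid at a speed proportional to their $L^\infty$ norm. So \eqref{eq:irrot} is optimal up to the value of $\kappa$, and no such bound holds in terms of the energy alone. The term $b$ in \eqref{eq:Rt} restricts $t$ to the order of the classical local existence time.
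\end{remark}

\begin{remark}[On \ref{eq:C}]
For fixed $\nu$, Leray-Hopf solutions have finite total speed \cite{FGT81}. The uniform bound in \ref{eq:C} is an assumption, which we do not prove. It involves no derivatives, and for $\varepsilon<1$ it lies below the Serrin class $L^2_tL^\infty_x$. In 2D, the result of \cite{BLN26} allows rougher data than ours. In 3D, the vanishing of the interior dissipation is listed as a hypothesis in a remark of \cite{BLN26}; Theorem \ref{thm:NSE} establishes it.
\end{remark}

\subsection{Notation}
\subsubsection{Constants, vectors and matrices}
We write $X\lesssim Y$ if $X\leq CY$ with $C$ depending only on $n$ and $k$. The open ball is $B(x,r)$, and $B(r)=B(0,r)$. Repeated indices are summed. We set
$$(\nabla v)_{ij}=\partial_jv_i,\qquad \curl v=\nabla v-(\nabla v)^T,\qquad (\dv A)_i=\partial_jA_{ij}.$$
Thus the vorticity is an antisymmetric matrix, and for smooth divergence-free $v$,
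\begin{equation}\label{eq:identities}
\Delta v=\dv\curl v,\qquad v\cdot\nabla v=(\curl v)v+\tfrac12\nabla|v|^2 .
\end{equation}
For an operator $A$ and a function $v$, we write $[A,v]f=A(vf)-vAf$.

\subsubsection{Function spaces and norms}
$C_w$ denotes weak continuity in time. The spaces $L^2_\sigma$ and $W^{1,2}_{0,\sigma}$ are the closures of the divergence-free test fields in $L^2$ and $W^{1,2}$. Since $k-1>\frac n2$, the space $H^{k-1}(\R^n)$ is an algebra, and $\|\hat f\|_{L^1}\lesssim\|f\|_{H^{k-1}}$. We shall also use that
\begin{equation}\label{eq:mono}
\|f\|_{x,r}\lesssim\|f\|_{y,r'}\qquad\text{if }B(x,r)\subset B(y,r').
\end{equation}
To see this, rescale so that $r'=1$. The terms of \eqref{eq:norm} with $j\geq\frac n2$ are immediate. For $j<\frac n2$, H\"older's inequality bounds the $j$-th term by $C\|\nabla^jf\|_{L^{n/j}}$, and $H^{k-1-j}(B(y,1))\subset L^{n/j}(B(y,1))$.

\subsubsection{Solution concepts}\label{ss:solutions}
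\begin{definition}[Locally dissipative solution]
Let $O\subset\R^n$ be bounded and open, and let $\nu\geq0$. We say that $u$ is a \textit{locally dissipative solution} on $O\times[0,T]$ if
\begin{itemize}
\item $u\in C_w([0,T];L^2(O))\cap L^3_\loc(O\times(0,T))$, with $\nabla u\in L^2(O\times(0,T))$ if $\nu>0$;
\item $u(\cdot,t)\to u_0$ strongly in $L^2_\loc(O)$ as $t\to0$;
\item for some $p\in L^{3/2}_\loc(O\times(0,T))$, both \eqref{eq:NSE} and \eqref{eq:LEI} hold in the sense of distributions.
\end{itemize}
On $\R^n$, we require this on every ball.
\end{definition}

\begin{definition}[Suitable Leray-Hopf solution, cf.\ \cite{CKN82}]
For $\nu>0$, this is a locally dissipative solution on $\Omega\times[0,T]$ that belongs to $C_w([0,T];L^2_\sigma(\Omega))\cap L^2(0,T;W^{1,2}_{0,\sigma}(\Omega))$ and satisfies
$$\|u(\cdot,t)\|_{L^2}^2+2\nu\int_0^t\|\nabla u\|_{L^2}^2\,ds\leq\|u_0\|_{L^2}^2\qquad\text{for all }t\in[0,T].$$
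\end{definition}

\section{Finite speed of propagation}

\subsection{Definitions and derivations}
Fix a radial function $\rho\in C_c^\infty(B(1))$ with
$$\int\rho\,dx=1,\qquad\int x^\alpha\rho\,dx=0\quad\text{for }1\leq|\alpha|\leq k .$$
A suitable linear combination of dilates of one radial bump function has these properties. Then
\begin{equation}\label{eq:symbol}
|1-\hat\rho(\xi)|\lesssim\min(1,|\xi|^k),\qquad|\nabla\hat\rho(\xi)|\lesssim|\xi|^{k-1}.
\end{equation}
For $\ell>0$ let $\rho_\ell=\ell^{-n}\rho(\cdot/\ell)$ and $Sf=\rho_\ell*f$. Let $\Phi$ be the fundamental solution of $\Delta$, and put $G=\Phi-\rho_\ell*\Phi$. By the mean value property, $G$ vanishes for $|x|\geq\ell$. Since $\Delta G=\delta_0-\rho_\ell$, every distribution $f$ satisfies
\begin{equation}\label{eq:G}
(1-S)f=G*\Delta f
\end{equation}
at distance greater than $\ell$ from the boundary of its domain.

\begin{proposition}\label{prop:kernels}
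Let $0<\ell\leq1$. For functions on $\R^n$ and $|\beta|\leq k+1$,
\begin{gather}
\|\partial^\beta Sf\|_{L^2}\lesssim\ell^{-|\beta|}\min\big(\|f\|_{L^2},\ \ell^{-n/2}\|f\|_{L^1}\big),\label{eq:K1}\\
\|\nabla^2G*f\|_{L^2}\lesssim\|f\|_{L^2},\qquad\|\nabla G*f\|_{L^2}\lesssim\ell^k\|f\|_{H^{k-1}},\label{eq:K2}\\
\|[\partial^\beta S,v]\nabla f\|_{L^2}\lesssim\ell^{-|\beta|}\|v\|_{H^k}\|f\|_{L^2},\label{eq:K3}\\
\|[S,v]f\|_{L^2}\lesssim\ell^k\|v\|_{H^k}\|f\|_{H^{k-1}}.\label{eq:K4}
\end{gather}
If $1\leq|\beta|\leq k$, then also
\begin{equation}\label{eq:K5}
\|[\partial^\beta S,v]f\|_{L^2}\lesssim\|v\|_{H^k}\|f\|_{H^{k-1}}.
\end{equation}
\end{proposition}

\begin{proof}
Estimate \eqref{eq:K1} is Young's inequality. Estimate \eqref{eq:K2} follows from \eqref{eq:symbol}, because $\hat G(\xi)=-(1-\hat\rho(\ell\xi))|\xi|^{-2}$. After an integration by parts, the operator in \eqref{eq:K3} has the kernel
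$$-\nabla_y\big[(\partial^\beta\rho_\ell)(x-y)\,(v(y)-v(x))\big].$$
It is supported in $|x-y|\leq\ell$ and bounded by $C\ell^{-n-|\beta|}\|\nabla v\|_{L^\infty}$. This gives \eqref{eq:K3}.

Now let $M$ be a Fourier multiplier whose symbol satisfies $|\nabla\mu(\xi)|\leq A(1+|\xi|)^{k-1}$. Then
$$|\mu(\xi)-\mu(\eta)|\lesssim A|\xi-\eta|\big((1+|\eta|)^{k-1}+|\xi-\eta|^{k-1}\big),$$
and Young's inequality in Fourier variables yields
$$\|[M,v]f\|_{L^2}\lesssim A\big(\|\widehat{\nabla v}\|_{L^1}\|f\|_{H^{k-1}}+\|v\|_{H^k}\|\hat f\|_{L^1}\big)\lesssim A\|v\|_{H^k}\|f\|_{H^{k-1}}.$$
For $\mu=\hat\rho(\ell\xi)$ we may take $A\lesssim\ell^k$, by \eqref{eq:symbol}. For $\mu=(i\xi)^\beta\hat\rho(\ell\xi)$ with $1\leq|\beta|\leq k$ we may take $A\lesssim1$, because $|\xi||\nabla\hat\rho(\xi)|$ is bounded. This proves \eqref{eq:K4} and \eqref{eq:K5}.
\end{proof}

Given a locally dissipative solution $u$, we set
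$$\ub:=Su,\qquad\ob:=\curl\ub=S\omega,\qquad w:=u-\ub,\qquad \mathcal Q:=u\otimes u-\ub\otimes\ub .$$
By \eqref{eq:identities} and \eqref{eq:G},
\begin{equation}\label{eq:wBS}
w=G*\dv\omega .
\end{equation}
The next proposition gives evolution equations for $|w|^2$ and $\ob$. The pressure $p$ does not appear in them, and every term contains a factor $w$ or $\ob$.

\begin{proposition}\label{prop:equations}
At distance greater than $2\ell$ from $\partial O$, in the sense of distributions,
\begin{equation}\label{eq:wenergy}
(\partial_t-\nu\Delta)\frac{|w|^2}{2}+\dv\Big(\frac{|w|^2}{2}u+\pi w\Big)+\nu|\nabla w|^2+D=w\cdot g,
\end{equation}
where
\begin{align}
\pi&:=-G*\dv(\ob\ub)-G*\dv\dv \mathcal Q-\ub\cdot Sw,\label{eq:pi}\\
g&:=-(1-S)(w\cdot\nabla\ub)-(Sw)_j\nabla\ub_j+S\dv(w\otimes w)\notag\\
&\qquad+[S,\ub_j]\partial_jw+[S,\ub_j]\ob_{\cdot j}.\label{eq:g}
\end{align}
Here $\ob_{\cdot j}$ is the $j$-th column of $\ob$. Moreover, for $|\alpha|\leq k-1$,
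\begin{equation}\label{eq:vort}
(\partial_t+\ub\cdot\nabla-\nu\Delta)\partial^\alpha\ob=-F_\alpha,
\end{equation}
where, with $Y_j:=w\otimes\nabla\ub_j-\nabla\ub_j\otimes w$,
\begin{equation}\label{eq:F}
\begin{split}
F_\alpha:={}&[\partial^\alpha\partial_jS,\ub_j](\ob+\curl w)+\partial^\alpha S\big(\ob\nabla\ub+(\nabla\ub)^T\ob\big)\\
&+\partial^\alpha S\big(\partial_jY_j+\curl(w\cdot\nabla\ub)\big)+\partial^\alpha S\curl\dv(w\otimes w).
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
Let $\bar p=Sp$ and $\tau=S(u\otimes u)-\ub\otimes\ub$. Mollifying \eqref{eq:NSE} gives
$$(\partial_t-\nu\Delta)\ub+\ub\cdot\nabla\ub+\nabla\bar p=-\dv\tau .$$
Thus $\ub$ is smooth in $x$, and $\partial_t\ub$ is locally $L^{3/2}$ in time with values in smooth functions. The product rule therefore applies to $u\cdot\ub$ and $|\ub|^2$, and gives
\begin{align*}
(\partial_t-\nu\Delta)(u\cdot\ub)&=-\dv\big((u\cdot\ub)u+p\ub+\bar pu\big)+u\cdot(w\cdot\nabla\ub)\\
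&\qquad-u\cdot\dv\tau-2\nu\nabla u:\nabla\ub,\\
(\partial_t-\nu\Delta)\tfrac12|\ub|^2&=-\dv\big(\tfrac12|\ub|^2\ub+\bar p\ub\big)-\ub\cdot\dv\tau-\nu|\nabla\ub|^2 .
\end{align*}
We combine these with the definition of $D$ and with $\ub\cdot(w\cdot\nabla\ub)=\dv(\frac12|\ub|^2w)$. The result is
\begin{equation}\label{eq:relative}
\begin{split}
(\partial_t-\nu\Delta)\frac{|w|^2}{2}+\dv\Big(\frac{|w|^2}{2}u+(p-\bar p)w\Big)&+\nu|\nabla w|^2+D\\
&=w\cdot(\dv\tau-w\cdot\nabla\ub).
\end{split}
\end{equation}

Next we separate the gradient part of $\dv\tau$. By \eqref{eq:identities},
\begin{equation}\label{eq:split}
\begin{split}
\dv(u\otimes u)&=\tfrac12\nabla|\ub|^2+\ob\ub+\dv \mathcal Q,\\
\dv \mathcal Q&=\ub\cdot\nabla w+w\cdot\nabla\ub+\dv(w\otimes w).
\end{split}
\end{equation}
Hence
$$\dv\tau=-\nabla(1-S)\tfrac12|\ub|^2-(1-S)(\ob\ub)+S\dv \mathcal Q .$$
Since $(1-S)\ub=Sw$, we have $(1-S)\ob=\curl Sw$. Therefore
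\begin{align*}
(1-S)(\ob\ub)&=(\curl Sw)\ub-[S,\ub_j]\ob_{\cdot j}\\
&=\ub\cdot\nabla Sw-\nabla(\ub\cdot Sw)+(Sw)_j\nabla\ub_j-[S,\ub_j]\ob_{\cdot j},\\
S(\ub\cdot\nabla w)&=\ub\cdot\nabla Sw+[S,\ub_j]\partial_jw .
\end{align*}
The two terms $\ub\cdot\nabla Sw$ cancel in $\dv\tau$, and we find
$$\dv\tau-w\cdot\nabla\ub=g+\nabla\big(\ub\cdot Sw-(1-S)\tfrac12|\ub|^2\big).$$
As $\dv w=0$, the gradient can be moved into the flux in \eqref{eq:relative}. This gives \eqref{eq:wenergy} with
$$\pi=(1-S)\big(p+\tfrac12|\ub|^2\big)-\ub\cdot Sw .$$
The divergence of \eqref{eq:NSE} and \eqref{eq:split} give $\Delta(p+\frac12|\ub|^2)=-\dv(\ob\ub)-\dv\dv \mathcal Q$. Now \eqref{eq:G} yields \eqref{eq:pi}.

Finally, since $\dv\ub=0$,
\begin{align*}
\curl(\ub\cdot\nabla\ub)&=\partial_j(\ub_j\ob)+\ob\nabla\ub+(\nabla\ub)^T\ob,\\
\curl(\ub\cdot\nabla w)&=\partial_j(\ub_j\curl w)+\partial_jY_j .
\end{align*}
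We apply $\partial^\alpha S\curl$ to \eqref{eq:NSE} and use $S(\ob+\curl w)=\ob$. This gives \eqref{eq:vort}.
\end{proof}

\subsection{A priori estimates}
For a fixed $\ell$, define
\begin{align*}
Z(x,r,t)&:=\|\ob(\cdot,t)\|_{x,r}+r^{k-1-\frac n2}\ell^{-k}\|w(\cdot,t)\|_{L^2(B(x,r))},\\
E(x,r,t)&:=Z(x,r,t)^2+\nu\,r^{2k-2-n}\ell^{-2k}\int_0^t\|\nabla w\|^2_{L^2(B(x,r))}\,ds .
\end{align*}
The last term is omitted if $\nu=0$. By \eqref{eq:mono} and $k-1>\frac n2$,
\begin{equation}\label{eq:Zmono}
Z(x,r,t)\lesssim Z(x,r',t)\qquad\text{for }r\leq r'.
\end{equation}

\begin{proposition}\label{prop:local}
Let $u$ be a locally dissipative solution on $O\times[0,T]$ with viscosity $\nu\geq0$. Let $r\geq\ell$ and $B(x,6r)\Subset O$, and suppose that $\|u(\cdot,t)\|_{L^\infty(B(x,6r))}\leq a(t)$ with $a\in L^1(0,T)$. Then, for all $t\in[0,T]$,
\begin{equation}\label{eq:local}
E(x,r,t)\lesssim Z(x,5r,0)^2+\int_0^t\Big(\frac{a(s)}{r}+\frac{\nu}{r^2}+Z(x,5r,s)\Big)Z(x,5r,s)^2\,ds .
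\end{equation}
If $\omega_0\in H^{k-1}(B(x,6r))$, then
\begin{equation}\label{eq:initial}
Z(x,5r,0)\lesssim\|\omega_0\|_{x,6r}.
\end{equation}
\end{proposition}

\begin{proof}
Replace $u(y,s)$ by $u(x+ry,rs)$. This replaces $\ell$, $\nu$ and $Z$ by $\ell/r$, $\nu/r$ and $rZ$, and it leaves both statements invariant. So we may assume that $x=0$, $r=1$ and $\ell\leq1$.

Write $Z=Z(0,5,s)$. Take $\chi\in C_c^\infty(B(4))$ with $\chi=1$ on $B(3)$. On $B(5)$ we have $|\ub|+|w|\lesssim a$, and hence $|\mathcal Q|\lesssim a|w|$. Interior elliptic estimates for $\Delta\ub=\dv\ob$, and the definition of $Z$, give
\begin{equation}\label{eq:inputs}
\|\chi\ub\|_{H^k}\lesssim a+Z,\qquad\|\chi\ob\|_{H^{k-1}}\lesssim Z,\qquad\|\chi w\|_{L^2}\lesssim\ell^kZ .
\end{equation}
The kernels in \eqref{eq:pi}, \eqref{eq:g} and \eqref{eq:F} are supported in the closed unit ball. So the values of $\pi$, $g$ and $F_\alpha$ on $B(2)$ do not change if $\ub,\ob,w$ are replaced by $\chi\ub,\chi\ob,\chi w$. We may thus use Proposition \ref{prop:kernels} together with \eqref{eq:inputs}.

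For $\pi$, we use \eqref{eq:K2} and the algebra property of $H^{k-1}$:
$$\|\pi\|_{L^2(B(2))}\lesssim\ell^k(a+Z)Z+a\,\ell^kZ .$$
For $g$, the first two terms of \eqref{eq:g} are bounded by $C\|\nabla(\chi\ub)\|_{L^\infty}\|\chi w\|_{L^2}$. By \eqref{eq:K1}, the third is bounded by $C\ell^{-1-n/2}\ell^{2k}Z^2\lesssim\ell^kZ^2$. The last two are covered by \eqref{eq:K3} and \eqref{eq:K4}. Thus
\begin{equation}\label{eq:pig}
\|\pi\|_{L^2(B(2))}+\|g\|_{L^2(B(2))}\lesssim\ell^k(a+Z)Z .
\end{equation}

For $F_\alpha$, the commutator acting on $\ob$ is covered by \eqref{eq:K5}, and the commutator acting on $\curl w$ by \eqref{eq:K3}. The second term of \eqref{eq:F} is covered by the algebra property. In the third term, at most $k$ derivatives fall on $S$, which acts on products of $w$ and $\nabla\ub$. By \eqref{eq:K1}, this term is bounded by $C\ell^{-k}(a+Z)\ell^kZ$. Again by \eqref{eq:K1}, the last term is bounded by $C\ell^{-k-1-n/2}\ell^{2k}Z^2\lesssim Z^2$. Thus
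\begin{equation}\label{eq:Fest}
\|F_\alpha\|_{L^2(B(2))}\lesssim(a+Z)Z .
\end{equation}

Take $\phi\in C_c^\infty(B(2);[0,1])$ with $\phi=1$ on $B(1)$. We test \eqref{eq:wenergy} with $\phi$, and use $D\geq0$ and \eqref{eq:pig}. In the sense of distributions on $(0,T)$,
\begin{align*}
\frac{d}{ds}\int\phi\frac{|w|^2}{2}+\nu\int\phi|\nabla w|^2
&\leq\int\Big(\frac{|w|^2}{2}(u\cdot\nabla\phi+\nu\Delta\phi)+\pi w\cdot\nabla\phi+\phi\,w\cdot g\Big)\\
&\lesssim\ell^{2k}(a+\nu+Z)Z^2 .
\end{align*}
For fixed $\ell$, the function $Z$ is bounded in time, so the right-hand side is integrable on $(0,T)$. Since the initial data are attained strongly, we may integrate from $0$ to almost every $t$. By weak continuity of $w$ and lower semicontinuity of the norm, the integrated inequality holds for every $t$.

The function $\ob$ is Lipschitz in time with values in smooth functions. From \eqref{eq:vort} and \eqref{eq:Fest},
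$$\frac{d}{ds}\int\phi|\partial^\alpha\ob|^2\leq\int\Big(|\partial^\alpha\ob|^2(\ub\cdot\nabla\phi+\nu\Delta\phi)+2\phi|F_\alpha||\partial^\alpha\ob|\Big)\lesssim(a+\nu+Z)Z^2 .$$
We integrate, sum over $|\alpha|\leq k-1$, and add $\ell^{-2k}$ times the inequality for $w$. This proves \eqref{eq:local}.

For \eqref{eq:initial}, extend $\omega_0$ from $B(6)$ to $H^{k-1}(\R^n)$. Then use $\ob(\cdot,0)=S\omega_0$, together with \eqref{eq:wBS} and \eqref{eq:K2}.
\end{proof}

The right-hand side of \eqref{eq:local} involves a larger ball than the left-hand side. We now close the estimate in a retreating region.

\begin{proposition}\label{prop:front}
There is $\kappa=\kappa(n,k)$ with the following property. Let $u$ be a locally dissipative solution on $B(R)\times[0,T]$, with viscosity $\nu\geq0$, satisfying \ref{eq:A} and \ref{eq:B}. Suppose that
$$J\geq\sup_t\|u(\cdot,t)\|_{L^2(B(R))},\qquad b>0,\qquad b\geq\kappa R\|\omega_0\|_{0,R},\qquad0<\delta<R/3,$$
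and put
$$d(x,t):=R-3\delta-|x|-\kappa\int_0^t(a(s)+b)\,ds .$$
There is $\ell_0=\ell_0(n,k,\delta,b,J)>0$ such that, if $0<\ell\leq\ell_0$ and $\nu\leq b\ell$, then
\begin{equation}\label{eq:front}
E(x,r,t)\leq\frac{b^2}{r^2},\qquad r=\ell+\frac{d(x,t)}{20},
\end{equation}
for all $x$ and $t\in[0,T]$ with $d(x,t)\geq0$.
\end{proposition}

\begin{proof}
For $\sigma\in\R$ let $\sigma_\pm=\max(\pm\sigma,0)$, and define
$$\lambda(\sigma):=\ell+\frac{\sigma_+}{20},\qquad m(\sigma):=\frac{b}{\lambda(\sigma)}\,e^{\sigma_-/\ell}.$$
Direct computation gives
\begin{equation}\label{eq:weights}
0\leq\lambda'\leq\frac1{20},\qquad|(\log m)'|\leq\frac1\lambda,\qquad\int_\sigma^\infty m^2\leq21\,\lambda(\sigma)\,m(\sigma)^2 .
\end{equation}
We require $\ell_0\leq\delta/6$. Then $\lambda(d(x,t))\leq R$, so that $m(d(x,t))\geq b/R$. We shall prove that, for all $s\in[0,T]$,
\begin{equation}\label{eq:claim}
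Z\big(y,\lambda(d(y,s)),s\big)\leq m(d(y,s))\qquad\text{for all }|y|\leq R-\delta .
\end{equation}

\textbf{Step 1: the outer shell.}
Let $R-2\delta\leq|y|\leq R-\delta$. Then $d(y,s)\leq-\delta$, so $\lambda=\ell$ and $m\geq b\ell^{-1}e^{\delta/\ell}$. On the other hand, Young's inequality gives $Z(y,\ell,s)\lesssim\ell^{-1-n/2}J$. So \eqref{eq:claim} holds at such points for all $s$, provided that $\ell_0$ is small enough in terms of $n,k,\delta,b,J$.

\textbf{Step 2: consequences of \eqref{eq:claim} at earlier times.}
Fix $|x|\leq R-2\delta$ and $t\in[0,T]$. For $s\leq t$ write
$$d_s=d(x,s),\qquad r_s=\lambda(d_s),\qquad r=r_t .$$
Then $d_s\geq d_t$ and $r_s\geq r\geq\ell$. Also $B(x,6r_s)\subset B(R-\delta)$. Indeed, $6r_s\leq\delta+(d_s)_+$, and $|x|+d_s\leq R-3\delta$.

Suppose that \eqref{eq:claim} holds at some time $s\leq t$. Cover $B(x,5r_s)$ by balls $B(y_i,r_s/2)$ with centres in $B(x,5r_s)$, their number depending only on $n$. Since $|d(y_i,s)-d_s|\leq5r_s$, the first two bounds in \eqref{eq:weights} give
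$$\lambda(d(y_i,s))\geq\tfrac34r_s,\qquad m(d(y_i,s))\leq e^7m(d_s).$$
Using \eqref{eq:Zmono} twice, we obtain
\begin{equation}\label{eq:earlier}
Z(x,5r,s)\lesssim Z(x,5r_s,s)\lesssim\sum_iZ(y_i,r_s/2,s)\lesssim m(d_s).
\end{equation}

We also have
\begin{equation}\label{eq:coefficient}
Z(x,5r,s)\lesssim\frac{a(s)+b}{r}.
\end{equation}
If $d_s\geq0$, this follows from \eqref{eq:earlier}, because $m(d_s)=b/r_s\leq b/r$. If $d_s<0$, then $d_t<0$ and $r=\ell$. In that case $Z(x,5\ell,s)\lesssim a(s)/\ell$, directly from the definitions of $\ob$ and $w$.

\textbf{Step 3: closing the estimate.}
Let $t_*$ be the largest number in $[0,T]$ such that \eqref{eq:claim} holds for all $0\leq s<t_*$. We allow $t_*=0$. With $x,t,r$ as in Step 2, put $t'=\min(t,t_*)$ and apply \eqref{eq:local}.

By \eqref{eq:initial} and \eqref{eq:mono}, the initial term satisfies
$$Z(x,5r,0)^2\lesssim\|\omega_0\|_{0,R}^2\leq\frac{b^2}{\kappa^2R^2}\leq\frac{m(d_t)^2}{\kappa^2}.$$
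On $(0,t')$ we use \eqref{eq:earlier}, \eqref{eq:coefficient} and $\nu/r^2\leq b/r$. We then change variables to $\sigma=d_s$, for which $d\sigma=-\kappa(a+b)\,ds$. By \eqref{eq:weights}, this part of the integral in \eqref{eq:local} is bounded by a constant times
$$\frac1r\int_0^{t}(a(s)+b)\,m(d_s)^2\,ds\leq\frac1{\kappa r}\int_{d_t}^\infty m(\sigma)^2\,d\sigma\leq\frac{21}{\kappa}\,m(d_t)^2 .$$
On $(t',t)$ we only use that $Z(x,5r,s)$ is bounded in terms of $\ell$, $R$ and $J$.

The implicit constants above depend only on $n$ and $k$. We may therefore fix $\kappa=\kappa(n,k)$ so large that
\begin{equation}\label{eq:closing}
E(x,r,t)\leq\tfrac12m(d_t)^2+C'\int_{t'}^t(a(s)+1)\,ds,
\end{equation}
where $C'$ may depend on $\ell$, $\nu$, $R$ and $J$, but not on $x$ or $t$.

Recall that $m(d_t)\geq b/R$ and $a\in L^1$. So there is $\eta>0$ such that \eqref{eq:closing} and Step 1 imply \eqref{eq:claim} at all times up to $\min(T,t_*+\eta)$. Hence $t_*=T$, and the last term in \eqref{eq:closing} vanishes. If $d(x,t)\geq0$, then $|x|\leq R-3\delta$ and $m(d_t)=b/r$. This proves \eqref{eq:front}.
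\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $\kappa$ be as in Proposition \ref{prop:front}, and fix $(x,t)$ with $d=R(t)-|x|>0$. Choose $b'>b$ and $\delta>0$ such that
$$d':=R-3\delta-|x|-\kappa\int_0^t(a+b')\,ds>0 .$$
Since $\nu=0$, Proposition \ref{prop:front} applies with $b'$ for all small $\ell$. It gives
$$\|S\omega(\cdot,t)\|_{x,r}\leq\frac{b'}{r},\qquad r=\ell+\frac{d'}{20}.$$
As $\ell\to0$, we have $S\omega(\cdot,t)\to\omega(\cdot,t)$ in the sense of distributions. Weak lower semicontinuity yields
$$\|\omega(\cdot,t)\|_{x,d'/20}\leq\frac{20\,b'}{d'}.$$
Letting $b'\downarrow b$ and $\delta\downarrow0$ proves \eqref{eq:mainest}. If $\omega_0=0$, then $b=0$, and \eqref{eq:irrot} follows.

Since $\Delta u=\dv\omega$ and $u\in L^\infty_tL^2_x$, interior elliptic estimates show that $u(\cdot,t)\in H^k_\loc(B(R(t)))$. The bounds are locally uniform in the region $\{|x|<R(t)\}$. In particular, $u$ and $\nabla u$ are locally bounded there. So is $\Delta p=-\partial_iu_j\partial_ju_i$. It follows that $\nabla p$, and hence $\partial_tu$, belong locally to $L^{3/2}_tL^2_x$ for $0<t<T$. We may therefore multiply \eqref{eq:NSE} by $u$ and use the chain rule, which gives $D=0$. \qed

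\subsection{Proof of Theorem \ref{thm:lagrange}}
Let $\eta>0$. Choose a smooth curve $Y$ with $Y(0)=X(0)$ and $|\dot Y-\dot X|\leq\eta$ on $[0,T]$. Put
$$v(y,t):=u(y+Y(t),t)-\dot Y(t),\qquad q(y,t):=p(y+Y(t),t)+\ddot Y(t)\cdot y .$$
Then $(v,q)$ solves the Euler equations. The computation leading to \eqref{eq:relative}, with $(\dot Y,-\ddot Y\cdot x,0)$ in place of $(\ub,\bar p,\tau)$, shows that the defect of $v$ is the translate of $D$. So $v$ is locally dissipative.

We have $\curl v(\cdot,0)=0$ in $B(R)$. Since $\dot X=u(X,t)$ and $|Y-X|\leq\eta T$,
$$\|v(\cdot,t)\|_{L^\infty(B(R))}\leq[u(\cdot,t)]_{C^\gamma}(R+\eta T)^\gamma+\eta .$$
By \eqref{eq:irrot}, $\omega(\cdot,t)$ vanishes on
$$\{|x-Y(t)|<R-\kappa(R+\eta T)^\gamma\Lambda(t)-\kappa\eta T\}.$$
Letting $\eta\to0$ gives the first assertion. The second follows because $R-\kappa R^\gamma\Lambda(t)>0$ whenever $R>(\kappa\Lambda(t))^{1/(1-\gamma)}$. \qed

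\section{Absence of interior anomalous dissipation in 3D}

\subsection{Proof of Theorem \ref{thm:NSE}}
Take $n=k=3$. Fix a compact set $K\subset\Omega$, and let
$$R:=\tfrac12\dist(K,\partial\Omega),\qquad\delta:=R/12,\qquad J:=\sup_\nu\|u_0^\nu\|_{L^2(\Omega)} .$$
For $z\in K$ we have $B(z,R)\subset\Omega(R)$. By \ref{eq:D},
$$b:=1+\kappa R\sup_{\nu}\sup_{z\in K}\|\omega_0^\nu\|_{z,R}<\infty .$$
We may assume $N(R)>0$. Define
$$t_K:=\min\Big\{T,\ \frac{R}{8\kappa b},\ \Big(\frac{R}{8\kappa N(R)}\Big)^{\frac{1+\varepsilon}{\varepsilon}}\Big\}.$$
By H\"older's inequality and \ref{eq:C}, for all $\nu$ and all $z\in K$,
\begin{equation}\label{eq:speed}
\kappa\int_0^{t_K}\big(\|u^\nu(\cdot,s)\|_{L^\infty(B(z,R))}+b\big)\,ds\leq\frac R4 .
\end{equation}

\textbf{Decomposition and dissipation.}
We apply Proposition \ref{prop:front} on $B(z,R)$, with $\ell=\nu/b$. This is allowed for $\nu\leq\nu_K:=\min(1,b\ell_0)$, and $\ell_0$ does not depend on $\nu$ or $z$. By \eqref{eq:speed}, the function $d$ is at least $R/2$ at the centre $z$ for $t\leq t_K$. So the radius in \eqref{eq:front} lies between $R/40$ and $R$.

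Write $u^\nu=\ub^\nu+w^\nu$ and $B'=B(z,R/40)$. In what follows, $C$ is independent of $\nu$ and $z$. From \eqref{eq:front},
\begin{equation}\label{eq:decomp}
\begin{gathered}
\sup_{t\leq t_K}\|\curl\ub^\nu\|_{H^2(B')}\leq C,\qquad\sup_{t\leq t_K}\|w^\nu\|_{L^2(B')}\leq C\nu^3,\\
\int_0^{t_K}\|\nabla w^\nu\|_{L^2(B')}^2\,dt\leq C\nu^5 .
\end{gathered}
\end{equation}
The energy inequality bounds $\ub^\nu$ in $L^2(B')$. With $B''=B(z,R/80)$, interior elliptic estimates then give
\begin{equation}\label{eq:H3}
\sup_{t\leq t_K}\|\ub^\nu\|_{H^3(B'')}\leq C .
\end{equation}
Hence $\int_0^{t_K}\int_{B''}|\nabla u^\nu|^2\,dx\,dt\leq C$. Covering $K$ by finitely many balls $B''$ proves \eqref{eq:nodiss}. Let $\mathcal O$ be the union of these balls.

\textbf{Convergence.}
For each divergence-free $\theta\in C_c^\infty(\Omega)$, the equation and the energy inequality show that the functions $t\mapsto\int u^\nu\cdot\theta\,dx$ are Lipschitz, uniformly in $\nu$. By the Arzel\`a-Ascoli theorem, a subsequence satisfies
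$$u^\nu(\cdot,t)\rightharpoonup u^E(\cdot,t)\quad\text{weakly in }L^2(\Omega),\text{ uniformly for }t\in[0,T].$$
This subsequence does not depend on $K$. By \eqref{eq:decomp} and \eqref{eq:H3}, $u^E(\cdot,t)$ is bounded in $H^3(\mathcal O)$ for $t\leq t_K$.

Take any times $t_\nu\in[0,t_K]$. The differences $(u^\nu-u^E)(\cdot,t_\nu)$ tend weakly to zero. On each ball $B''$, they lie within $L^2$ distance $C\nu^3$ of a bounded subset of $H^3(B'')$. By Rellich's theorem they tend to zero in $L^2(\mathcal O)$. Thus
$$u^\nu\to u^E\quad\text{in }L^\infty(0,t_K;L^2(\mathcal O)).$$
Convergence in $L^3$ follows from $\|f\|_{L^3}^3\leq\|f\|_{L^2}^2\|f\|_{L^\infty}$, from \ref{eq:C}, and from the boundedness of $u^E$ on $\mathcal O\times(0,t_K)$. Finally, we pass to the limit in \eqref{eq:NSE}, tested against divergence-free fields supported in $\mathcal O\times(0,t_K)$. This shows that $u^E$ solves the Euler equations there. \qed

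\end{document}
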